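\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{IntroThm}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\mS}{{\mathbb S}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\SH}{{\mathcal{SH}}}
\newcommand{\DM}{{DM}}
\newcommand{\eff}{{\rm eff}}
\newcommand{\gm}{{\rm gm}}
\newcommand{\et}{{\text{\rm \'et}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\CH}{\operatorname{CH}}
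\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\phi}{\varphi}
\newcommand{\0}{\emptyset}

\begin{document}

\title{Motives and the Hasse principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a surface over a number field which violates the Hasse principle and has the $\P^1$-stable homotopy type of a rational surface. Over every number field, we construct a variety with the integral Chow motive of a rational variety, with no \'etale Brauer--Manin obstruction, and with no rational point.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
In \cite{Levine}, Levine shows that, in characteristic zero, a single $\P^1$-loop is enough to put transfers on the zeroth slice of an $S^1$-spectrum. Zero-cycles have transfers and rational points do not, and he traces his work in part to a question discussed with Esnault, which we paraphrase as follows.
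\begin{enumerate}
\item Let $X$ be a smooth projective variety over a field $k$, with a 0-cycle of degree one. Can a condition of a motivic kind guarantee that $X(k)\neq\0$?
\end{enumerate}
The objects he proposes to examine are the spaces $\Omega^n_{\P^1}\Sigma^n_{\P^1}X_+$.

Asok and Haesemeyer have treated the two ends of this sequence. The $S^1$-spectrum $\Sigma^\infty_sX_+$ detects rational points \cite{AH1}. On the other hand, over an infinite perfect field of characteristic $\neq2$, the structure map $\Sigma^\infty_{\P^1}X_+\to\mS$ has a section exactly when $X$ has a 0-cycle of degree one \cite{AH2}. This does not settle (1), since the object $\Sigma^\infty_{\P^1}X_+$ carries much more information than the existence of a section. Over a finite field, for example, it determines the number of rational points. We therefore test (1) under a very favorable hypothesis.
\begin{enumerate}
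\item[(2)] Let $k$ be a number field. Suppose that $X$ has points in all completions of $k$, and that $X$ has the $\P^1$-stable homotopy type of a smooth projective $k$-rational variety. Is $X(k)\neq\0$?
\end{enumerate}
The answer is no, already for surfaces.

\begin{IntroThm}\label{IntroThm:Surface}
Let $k$ be a number field containing the $105$th roots of unity. There are a smooth projective surface $X$ over $k$, and a blow-up $Y$ of $\P^2_k$ at a closed point of degree nine, with the following properties:
\begin{enumerate}
\item $X(k_v)\neq\0$ for every place $v$ of $k$, and $X(k)=\0$.
\item There is an isomorphism $\Sigma^\infty_{\P^1}X_+\cong\Sigma^\infty_{\P^1}Y_+$ in $\SH(k)$, over $\mS$. The induced isomorphism of integral Chow motives is compatible with the diagonals.
\item $\Sigma^n_{\P^1}X_+\cong\Sigma^n_{\P^1}Y_+$ in the unstable category $\sH_\bullet(k)$, for all $n\ge4$.
\end{enumerate}
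\end{IntroThm}

Thus no theory represented in $\SH(k)$ distinguishes $X$ from $Y$, and their motivic cohomology rings agree, compatibly with all stable operations. For $n\ge4$ the spaces $\Omega^n_{\P^1}\Sigma^n_{\P^1}X_+$ and $\Omega^n_{\P^1}\Sigma^n_{\P^1}Y_+$ are isomorphic, and hence so are their $S^1$-spectra and all their slices. If we let the dimension grow, the roots of unity are not needed.

\begin{IntroThm}\label{IntroThm:All}
Over every number field $k$ there are smooth projective varieties $X$ and $Y$ of the same dimension, such that $X$ has points in all completions of $k$ and none in $k$, $Y$ is $k$-rational, and $\Sigma^\infty_{\P^1}X_+\cong\Sigma^\infty_{\P^1}Y_+$ in $\SH(k)$.
\end{IntroThm}

These two results are proven in section~\ref{sec:Stable}. The surface $X$ is a twisted form of a Dolgachev surface with fibers of multiplicities $2$, $5$ and $7$. Its fundamental group is perfect, so the motive does not register it, but it is large enough to confine the rational points to finitely many fibers. One might then hope that the motive and the \'etale covers together suffice.
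\begin{enumerate}
\item[(3)] Suppose that $X$ has the integral Chow motive of a $k$-rational variety, and that its \'etale Brauer--Manin set is non-empty. Is $X(k)\neq\0$?
\end{enumerate}
This fails as well.

\begin{IntroThm}\label{IntroThm:Etale}
Over every number field $k$ there is a smooth projective variety $W$ such that
\begin{enumerate}
\item the integral Chow motive of $W$ is isomorphic to that of a smooth projective $k$-rational variety,
\item $W(\mathbf A_k)^{\et,\Br}\neq\0$,
\item $W(k)=\0$.
\end{enumerate}
\end{IntroThm}

For the proof, given in section~\ref{sec:Etale}, we take the Weil restriction of the variety of theorem~\ref{IntroThm:All} along a ramified double cover of a base with few rational points. The ramification kills the fundamental group of the fiber, and norms in motivic homotopy theory control the motive away from the branch locus. An argument with blow-ups (proposition~\ref{prop:Blowup}) then corrects the contribution of the boundary. This last step is carried out for motives only; we do not obtain an isomorphism in $\SH(k)$ in theorem~\ref{IntroThm:Etale}.

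We mention the closest earlier work. Parimala \cite{Parimala} found a projective homogeneous variety over $\Q_p((t))$ with a 0-cycle of degree one and no rational point. Fiammengo and L\"uders \cite{FL} have recently separated $\A^1$-connectedness from its stable version for rationally connected complex varieties. Failures of the Hasse principle beyond the Brauer--Manin and \'etale Brauer--Manin obstructions are due to Skorobogatov \cite{Sko} and Poonen \cite{Poonen}, respectively, and Smeets \cite{Smeets} gave examples with trivial Albanese variety. We use Poonen's fibration argument in lemma~\ref{lem:Poonen}. The use of multiple fibers to restrict rational points comes from Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer \cite{CSS} and from Darmon and Granville \cite{DG}. Surfaces with Tate or Artin--Tate integral motives have been studied by Vial \cite{Vial} and Gille \cite{Gille2}, and section~\ref{sec:Motive} follows the same lines.

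\ \\
{\bf Notation and conventions}.
All fields have characteristic zero, and varieties are geometrically integral. We write $G_k$ for the absolute Galois group of $k$, $\bar V$ for $V_{\bar k}$, and $R_{S'/S}$ for Weil restriction. In $\SH(k)$ we omit $\Sigma^\infty_{\P^1}$ from the notation, write $[-,-]$ for the group of morphisms, and let $T$ denote the pointed $\P^1$.

Motives have integral coefficients and are covariant. We regard Chow motives as a full subcategory of $\DM_\gm(k)\subset\DM(k)$, and use the Gysin triangle, the blow-up formula and the cancellation theorem as in \cite{Voev}. We write $M$ for the motive of a scheme or of an object of $\SH(k)$, and set $\LL=\Z(1)[2]$. For a polynomial $p=\sum a_jx^j$ with coefficients $a_j\ge0$ in $\Z$ and a motive $N$, we set $N\cdot p=\bigoplus_j(N\otimes\LL^j)^{\oplus a_j}$.

\section{A Dolgachev surface}\label{sec:Surface}
Until further notice, $k$ is a number field containing the $105$th roots of unity, and $\omega\in k$ is a primitive cube root of unity.

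Let $J\to\P^1$ be the rational elliptic surface given by the Hesse pencil
\[
x^3+y^3+z^3=3txyz,
\]
and let $E$ be its generic fiber, with a base point of the pencil as origin. The singular fibers are four triangles, of split type $I_3$, lying over
\[
t_1=1,\quad t_2=\omega,\quad t_3=\omega^2,\quad t_4=\infty.
\]
The nine base points form the group
\[
\Gamma:=E(k(t))=E(\bar k(t))\cong(\Z/3)^2.
\]
We set $(m_1,m_2,m_3,m_4)=(2,5,7,1)$.

\begin{lem}\label{lem:Exist}
There is a smooth projective surface $D$ over $k$, with a relatively minimal genus one fibration $\pi:D\to\P^1$ and an action of $\Gamma$ over $\P^1$, such that
\begin{enumerate}
\item the geometric fiber over $t_i$ is $m_i$ times a triangle of $(-2)$-curves,
\item all other fibers are smooth, and $\Gamma$ acts freely on them.
\end{enumerate}
\end{lem}

\begin{proof}
For $a\in\P^1(\bar k)$, let $K_a$ be the completion of $\bar k(t)$ at $a$. Since $J$ is rational, the theory of Ogg and Shafarevich \cite[chapter V, \S\S4, 6]{CD} shows that the map
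\[
H^1(\bar k(t),E)\to\bigoplus_aH^1(K_a,E)
\]
is bijective. At $a=t_i$, the Tate uniformization gives $G_k$-equivariant isomorphisms
\[
H^1(K_a,E)\cong H^2(K_a,\Z)\cong\Hom(\hat\Z(1),\Q/\Z).
\]
Choose a class $\bar\xi\in H^1(\bar k(t),E)$ whose component at $t_i$ has order $m_i$, and whose other components vanish. It has order $70$, and it is $G_k$-invariant because $\mu_{70}\subset k$. The obstruction to lifting $\bar\xi$ to $H^1(k(t),E)$ lies in $H^2(k,\Gamma)$. It is killed by $70$ and by $3$, hence vanishes.

Let $D$ be the minimal regular model of the $E$-torsor defined by a lifting. Translation by $\Gamma$ extends to $D$ by minimality. If $J_a$ has type $I_n$ and the component of $\bar\xi$ at $a$ has order $m$, then $D_a$ has type ${}_mI_n$ \cite[theorem 6.6]{LLR}; this gives (1). Near any other point of $\P^1$, the surface $D$ is \'etale locally isomorphic to $J$, equivariantly for $\Gamma$. This gives (2).
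\end{proof}

Let $F$ be the class of a fiber of $\pi$. Write $F_i=\sum_{j\in\Z/3}C_{ij}$ for the reduced fiber of $\bar D$ over $t_i$, and set $n_i=70/m_i$. Note that $n_i$ is prime to $3$.

\begin{lem}\label{lem:Pic}
We have $p_g(D)=q(D)=0$, and $\Pic\bar D$ is a torsion-free unimodular lattice of rank ten. There is a primitive class $f\in\Pic\bar D$ with $F_i=n_if$ for all $i$, and $K_D=81f$.
\end{lem}

\begin{proof}
The Euler number of $\bar D$ is $12$, so $\chi(\sO_D)=1$. The canonical bundle formula reads
\[
K_D=-F+\sum_i(m_i-1)F_i.
\]
Thus $p_g=h^0(\P^1,\sO(-1))=0$, and so $q=0$. For any embedding $\bar k\subset\C$ we then have $\Pic\bar D=H^2(D(\C),\Z)$, which has rank ten and is unimodular modulo torsion.

As $2$, $5$ and $7$ are pairwise coprime, the relations $m_iF_i=F$ show that the $F_i$ generate an infinite cyclic group $\Z f$, with $F_i=n_if$. Hence $K_D=(140-35-14-10)f=81f$.

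Suppose that $x\in\Pic\bar D$ is numerically a rational multiple of $f$. Then $\chi(x)=1$ by Riemann--Roch, so $x$ or $K_D-x$ is effective. The effective divisor in question is vertical and has square zero. By Zariski's lemma it is a sum of reduced fibers, and thus $x\in\Z f$. It follows that $\Pic\bar D$ is torsion-free and that $f$ is primitive.
\end{proof}

Since $\Gamma$ has odd order, it acts on each triangle by rotations. Define $\rho_i:\Gamma\to\Z/3$ by $\gamma C_{ij}=C_{i,j+\rho_i(\gamma)}$.

\begin{prop}\label{prop:Lattice}
1. Each $\rho_i$ is surjective, and each $\gamma\in\Gamma$ lies in the kernel of some $\rho_i$.\\
\\
2. There are classes $h,e\in\Pic\bar D$, with $h^2=1$ and $e^2=-1$, such that $h$ and the nine classes $\gamma e$, $\gamma\in\Gamma$, form an orthogonal basis, and $f=3h-\sum_\gamma\gamma e$.
\end{prop}

\begin{proof}
Suppose that $\rho_i=0$. Then $\Gamma$ fixes a node of $F_i$ and both of its branches, and acts faithfully on the tangent space by two characters $\alpha$ and $\beta$. A parameter on $\P^1$ at $t_i$ is $\Gamma$-invariant, and is a unit times $(uv)^{m_i}$, where $u$ and $v$ define the branches. Thus $(\alpha\beta)^{m_i}=1$, and so $\alpha\beta=1$. This is impossible, as $\Gamma$ is not cyclic. Therefore each $\rho_i$ is surjective. If $r(\gamma)$ denotes the number of $i$ with $\rho_i(\gamma)\neq0$, we find
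\begin{equation}\label{eqn:Count}
\sum_{\gamma\neq1}r(\gamma)=4\cdot6=24.
\end{equation}

The space $(f^\perp/\Z f)\otimes\Q$ has dimension eight, so it is the orthogonal sum of the four planes spanned by the triangles. Consequently
\begin{equation}\label{eqn:Square}
y^2=-\frac13\sum_{i,j}(y\cdot C_{ij})^2\quad\text{for }y\in f^\perp.
\end{equation}
Indeed, on each plane the two sides are quadratic forms which agree on the three vectors $C_{ij}$.

By lemma~\ref{lem:Pic} there are classes $e$ with $e\cdot f=1$. Choose one for which $\sum a_{ij}^2$ is minimal, where $a_{ij}=e\cdot C_{ij}$. We have $\sum_ja_{ij}=n_i$, and replacing $e$ with $e\pm C_{ij}$ changes $\sum a_{ij}^2$ by $6\pm2(n_i-3a_{ij})$. Thus $|3a_{ij}-n_i|\le3$. Since $3\nmid n_i$, each $a_{ij}$ is one of the two integers nearest to $n_i/3$, and for fixed $i$ both values occur.

It follows that, if $\rho_i(\gamma)\neq0$, the three numbers $(e-\gamma e)\cdot C_{ij}$ are $1,-1,0$ in some order. If $\rho_i(\gamma)=0$, they vanish. By \eqref{eqn:Square},
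\[
(e-\gamma e)^2=-\frac23\,r(\gamma).
\]
This is an integer, so $r(\gamma)$ is $0$ or $3$. By \eqref{eqn:Count}, $r(\gamma)=3$ for all eight elements $\gamma\neq1$, which completes the proof of (1).

Next, $e^2\equiv K_D\cdot e\equiv1\pmod2$. Adding a multiple of $f$ to $e$ does not change the $a_{ij}$, and allows us to assume $e^2=-1$. The equation $(e-\gamma e)^2=-2$ now gives $e\cdot\gamma e=0$ for $\gamma\neq1$. The orthogonal complement of the $\gamma e$ is a unimodular summand of rank one, positive by the Hodge index theorem; let $h$ be a generator. As $f\cdot\gamma e=1$ and $f^2=0$, we have $f=\pm3h-\sum\gamma e$, and we choose the sign of $h$ accordingly.
\end{proof}

For a continuous homomorphism $\chi:G_k\to\Gamma$, let $D^\chi$ be the corresponding twist of $D$. Thus $\overline{D^\chi}=\bar D$, with $\sigma\in G_k$ acting by $\chi(\sigma)\circ\sigma$. The twist inherits the action of $\Gamma$ and the maps to $D/\Gamma$ and $\P^1$.

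\begin{lem}\label{lem:Split}
After replacing $D$ with a twist, $G_k$ acts trivially on $\Pic\bar D$. The curves $C_{ij}$ and the nodes of the triangles are then defined over $k$.
\end{lem}

\begin{proof}
An element $\sigma\in G_k$ acts by an isometry which fixes $f$ and commutes with $\Gamma$. It preserves the non-degenerate plane $(\Pic\bar D)^\Gamma=\Z h\oplus\Z\sum\gamma e$ and fixes the isotropic vector $f$ in this plane, so it fixes $h$. It therefore permutes the vectors $\pm\gamma e$ of square $-1$ in $h^\perp$, and the signs are preserved since $f\cdot\gamma e=1$. A permutation of the $\gamma e$ commuting with $\Gamma$ is given by an element of $\Gamma$. Thus $G_k$ acts through a homomorphism $\psi:G_k\to\Gamma$, and we twist by $\psi^{-1}$.

For the last assertion, $C_{ij}$ is the only irreducible curve in its class, and each node is the intersection of two of the $C_{ij}$.
\end{proof}

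From now on, $D$ is chosen as in lemma~\ref{lem:Split}. In particular $D(k)\neq\0$.

\section{Twists and rational points}\label{sec:Points}
We recall a consequence of Faltings' theorem, due to Darmon and Granville \cite[\S3]{DG}; see \cite{Darmon} for the formulation over number fields. Let $S$ be a finite set of places of $k$, containing the infinite places. Since $\frac12+\frac15+\frac17<1$, there are only finitely many $t\in k\setminus\{t_1,t_2,t_3\}$ such that
\begin{equation}\label{eqn:DG}
m_i\ \text{ divides }\ \max(0,v(t-t_i))\quad\text{for all }v\notin S\text{ and }i=1,2,3.
\end{equation}

\begin{prop}\label{prop:Finite}
There is a finite set $\Sigma\subset\P^1(k)$ which contains the image of $D^\chi(k)$ for every $\chi$.
\end{prop}

\begin{proof}
Let $Q=D/\Gamma$, with its map $\pi_Q:Q\to\P^1$. As all the twists map to $Q$, it suffices to show that $\pi_Q(Q(k))$ is finite. The norm of $F_i$ is an effective Cartier divisor $N_i$ on the normal projective surface $Q$, and
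\[
m_iN_i=9\,\pi_Q^*(t_i).
\]
For suitable $S$, the map $\pi_Q$, the divisors $N_i$ and these identities extend to a projective model of $Q$ over the $S$-integers. A point $x\in Q(k)$ extends to a section of this model. If $t=\pi_Q(x)$ is none of the $t_i$, pulling back the identities along the section shows that $m_i$ divides $9\max(0,v(t-t_i))$ for $v\notin S$ and $i=1,2,3$. As $m_i$ is prime to $3$, $t$ satisfies \eqref{eqn:DG}.
\end{proof}

Let $p$ and $q$ be distinct prime numbers, unramified in $k$, with
\[
p\equiv q\equiv-1\pmod9.
\]
The field $L=k(\sqrt[3]p,\sqrt[3]q)$ is Galois over $k$ with group $(\Z/3)^2$. Identifying this group with $\Gamma$ gives a surjection $\chi_{p,q}:G_k\to\Gamma$.

\begin{prop}\label{prop:Hasse}
Let $X=D^\chi$, with $\chi=\chi_{p,q}$. Then $X(k_v)\neq\0$ for all places $v$. If $p$ is sufficiently large, then $X(k)=\0$.
\end{prop}

\begin{proof}
We first check that all decomposition groups of $L/k$ are cyclic. This is clear at places not dividing $3pq$. Both $p$ and $q$ are cubes in $\Q_3$. As $p\equiv q\equiv2\pmod3$, the unit $q$ is a cube in $\Q_p$ and the unit $p$ is a cube in $\Q_q$. This covers the remaining places.

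Thus $\chi(G_{k_v})$ is generated by one element $\gamma$. By proposition~\ref{prop:Lattice}(1), $\gamma$ fixes the nodes of one of the triangles. These are $k$-points of $D$, so they are $k_v$-points of $X$.

Since $\rho_i\circ\chi$ is surjective, $G_k$ permutes the three components of the fiber of $X$ over $t_i$ transitively. No point lies on all three components, so this fiber has no $k$-point.

Finally, take $t\in\Sigma$ different from the $t_i$. Then $D_t\to D_t/\Gamma$ is an \'etale $\Gamma$-torsor over a projective curve. By the Chevalley--Weil theorem, there is a finite set of places $S_t$ outside of which its fibers over all $k$-points are unramified. If $X_t(k)\neq\0$, then one of these fibers is $\Spec L$. But $L/k$ is ramified at the places over $p$. Thus $X(k)=\0$ as soon as $p$ lies under no place in any of the finitely many sets $S_t$.
\end{proof}

\section{The motive}\label{sec:Motive}
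In this section $\chi$ is any homomorphism for which $D^\chi$ has points in all completions of $k$. The cases we need are $\chi=\chi_{p,q}$ and $\chi=1$.

Let $\Lambda$ be the finite \'etale $k$-scheme corresponding to the $G_k$-set $\{\gamma e\}\subset\Pic\overline{D^\chi}$. Choose a closed embedding $\Lambda\subset\P^2_k$, and let $Y_\chi$ be the blow-up of $\P^2_k$ along $\Lambda$. We let $V$ denote either $D^\chi$ or $Y_\chi$, and define classes
\[
h\in\Pic V,\qquad\epsilon\in\Pic(V\times\Lambda).
\]
For $Y_\chi$, these are the class of a line and the tautological exceptional curve. For $V=D^\chi$ and a finite extension $k'$ of $k$, the existence of local points shows that $\Br k'\to\Br V_{k'}$ is injective. Hence $\Pic V_{k'}=(\Pic\bar V)^{G_{k'}}$. The class $h$ of proposition~\ref{prop:Lattice} therefore descends to $V$, and there is a class $\epsilon$ whose restriction to the geometric component indexed by $\gamma e$ is $\gamma e$.

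Set
\[
P=\Z\oplus\LL\oplus\LL^2\oplus(M(\Lambda)\otimes\LL).
\]
The classes $(1,h,h^2,\epsilon)$ define a morphism $\phi_V:M(V)\to P$.

\begin{prop}\label{prop:Motive}
$\phi_V$ is an isomorphism. The resulting isomorphism $M(D^\chi)\cong M(Y_\chi)$ is compatible with the diagonals.
\end{prop}

\begin{proof}
For $Y_\chi$ the first assertion is the blow-up formula, so take $V=D^\chi$. The classes $(h^2,h,1,-\epsilon)$ define a morphism $\psi:P\to M(V)$. Morphisms between sums of motives $M(\Lambda')\otimes\LL^j$, with $\Lambda'$ finite \'etale, are determined by their base change to $\bar k$. Thus proposition~\ref{prop:Lattice}(2) gives $\phi_V\psi=\id$. We must show that the idempotent $\theta=\id-\psi\phi_V$ vanishes.

Embed $\bar k$ in $\C$. The surface $V_\C$ is elliptic, with $p_g=q=0$, so $\CH_0(V_\C)=\Z$ by the theorem of Bloch, Kas and Lieberman \cite{BKL}. Its integral cohomology is torsion-free, by lemma~\ref{lem:Pic} and Poincar\'e duality. A complex surface with these two properties has $\CH_0=\Z$ over every extension of $\C$ \cite[proposition 1.9]{ACP}. As $q=0$, the groups $\CH_1$ and $\CH_2$ are likewise unchanged by extension of $\C$. A smooth projective variety whose Chow groups do not grow under any field extension has as its motive a sum of powers of $\LL$ \cite[theorem 4.1]{Totaro}. Now $\phi_V$ is bijective on $\CH_*(V_\C)$ by proposition~\ref{prop:Lattice}(2), and therefore $\theta_\C=0$.

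Rost nilpotence holds for surfaces in characteristic zero \cite{Gille} (see also \cite[theorem 4.1]{RS}): each element in the kernel of $\End M(V)\to\End M(V_\C)$ is nilpotent. Hence $\theta=0$.

The diagonals of $D^\chi$ and $Y_\chi$ give two morphisms $P\to P\otimes P$, which we may compare over $\bar k$. There they are given by the multiplication tables of the two Chow rings in the bases $1,h,\gamma e,h^2$, and these tables are the same.
\end{proof}

\section{The stable homotopy type}\label{sec:Stable}
We keep the notation of section~\ref{sec:Motive}, and proceed to lift proposition~\ref{prop:Motive} to $\SH(k)$. We use Morel's theorems that the sphere spectrum is connective and that its zeroth homotopy module is $\mathbf K^{MW}_*$ \cite{Morel}. For a smooth surface $S$ they give
\begin{equation}\label{eqn:Cohomotopy}
[S_+,T^{\wedge j}]=0\ \text{ for }j\ge3,\qquad[S_+,T^{\wedge2}]=H^2(S,\mathbf K_2^{MW}).
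\end{equation}

\begin{lem}\label{lem:Lift}
Let $S$ be a smooth surface over a field and take $c\in\Pic S$. There is a stable map $a_c:S_+\to\P^2_+$ over $\mS$, such that $M(a_c):M(S)\to\Z\oplus\LL\oplus\LL^2$ is $(1,c,c^2)$.
\end{lem}

\begin{proof}
The class $c$ gives a map $S\to\P^\infty\cong B\G_m$ in the unstable homotopy category. The cofiber of $\P^2_+\to\P^\infty_+$ has an exhaustive filtration with layers $T^{\wedge j}$, $j\ge3$. By \eqref{eqn:Cohomotopy} and the compactness of $S_+$, the stable map $S_+\to\P^\infty_+$ lifts to $\P^2_+$.
\end{proof}

\begin{lem}\label{lem:Top}
For each finite extension $k'$ of $k$, the map
\[
[V_{k'+},T^{\wedge2}]\to\CH^2(V_{k'})=\Z
\]
is an isomorphism.
\end{lem}

\begin{proof}
We work over $k'$ and drop it from the notation. Let $a=a_h:V_+\to\P^2_+$. On a surface we have $H^2(-,\mathbf K^M_j)=H^{j+2}(-,\Z(j))$. The summand $M(\Lambda)\otimes\LL$ of $M(V)$ contributes $H^j(\Lambda,\Z(j-1))=0$ to this group. Thus proposition~\ref{prop:Motive} shows that
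\[
a^*:H^2(\P^2,\mathbf K^M_j)\to H^2(V,\mathbf K^M_j)
\]
is an isomorphism for all $j$. As $H^2$ is right exact on surfaces, $a^*$ is also surjective for the coefficients $\mathbf K^M_j/2$.

By the Milnor conjecture \cite{OVV} and \cite{Morel}, we have the exact sequences
\[
0\to\mathbf I^3\to\mathbf K_2^{MW}\to\mathbf K_2^M\to0,\qquad
0\to\mathbf I^{j+1}\to\mathbf I^j\to\mathbf K_j^M/2\to0.
\]
These come from exact sequences of homotopy modules, so $a^*$ is compatible with them. The field $k'$ is totally imaginary, and hence has $2$-cohomological dimension two. Therefore $\mathbf I^j$ vanishes on surfaces over $k'$ for $j>4$. By descending induction, $a^*$ is surjective on $H^2(-,\mathbf I^j)$ for $j\ge3$, and then on $H^2(-,\mathbf K_2^{MW})$.

The top cell of $\P^2$ is attached by the Hopf map $\eta$, so
\[
[\P^2_+,T^{\wedge2}]=K_0^{MW}(k')/\eta K_1^{MW}(k')=\Z.
\]
Thus $[V_+,T^{\wedge2}]$ is cyclic, and its generator maps to the generator $h^2$ of $\CH^2(V)=\Z$.
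\end{proof}

\begin{prop}\label{prop:Stable}
There is an isomorphism
\[
V_+\cong\P^2_+\vee(\Lambda_+\wedge T)
\]
in $\SH(k)$, over $\mS$, whose motive is given by the classes $(1,h,h^2,h-\epsilon)$.
\end{prop}

\begin{proof}
Let $\Spec k'$ be a component of $\Lambda$, and let $c\in\Pic V_{k'}$ be the restriction of $h-\epsilon$. The 0-cycle $c^2$ has degree zero, so $c^2=0$. Compose $a_c$ with $\P^2_+\to\P^2$, and consider the cofiber sequence
\[
T\to\P^2\to T^{\wedge2}.
\]
The resulting element of $[V_{k'+},T^{\wedge2}]$ has image $c^2$ in $\CH^2(V_{k'})$, and so vanishes by lemma~\ref{lem:Top}. Hence $c$ is the motive of a map $V_{k'+}\to T$ in $\SH(k')$.

For a finite \'etale morphism, the left and right adjoints of pull-back agree, both in $\SH$ and in $\DM$. The maps just constructed are therefore adjoint to a map $b:V_+\to\Lambda_+\wedge T$ in $\SH(k)$, with motive $h-\epsilon$. The motive of
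\[
(a_h,b):V_+\to\P^2_+\vee(\Lambda_+\wedge T)
\]
differs from $\phi_V$ by an automorphism of $P$. Thus the cone of $(a_h,b)$ is a compact object with zero motive. Over a perfect field of finite $2$-cohomological dimension such an object is zero, by Bachmann's conservativity theorem \cite{Bachmann}.
\end{proof}

To desuspend, we use the Freudenthal theorem of Asok, Bachmann and Hopkins \cite[theorem 1]{ABH}. It states that, in characteristic zero, if a pointed space $\mathcal Y$ is weakly $S^{a,b}$-cellular with $a-b\ge2$ and $b\ge2$, then the fiber of $\mathcal Y\to\Omega_{\P^1}\Sigma_{\P^1}\mathcal Y$ is weakly $S^{a',2b}$-cellular, where $a'=\min(2a-1,a+2b-1)$.

\begin{lem}\label{lem:Desuspend}
Let $U$ and $U'$ be smooth $k$-schemes of dimension $d$, with $U_+\cong U'_+$ in $\SH(k)$. Then $\Sigma^n_{\P^1}U_+\cong\Sigma^n_{\P^1}U'_+$ in $\sH_\bullet(k)$ for $n\ge d+2$.
\end{lem}

\begin{proof}
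Take $U_1,U_2\in\{U,U'\}$. The space $\mathcal Y=\Sigma^n_{\P^1}U_{2+}$ is weakly $S^{2n,n}$-cellular. The fiber $\mathcal F$ of $\mathcal Y\to\Omega_{\P^1}\Sigma_{\P^1}\mathcal Y$ is therefore weakly $S^{4n-1,2n}$-cellular, and in particular $(2n-2)$-connected. So is $\Omega^n_{\G_m}\mathcal F$, whose homotopy sheaves are contractions of those of $\mathcal F$. Hence every map $S^i\wedge U_{1+}\to\Omega^n_{\G_m}\mathcal F$ with $i+d\le2n-2$ is null. This applies to $i=n$ and $i=n-1$, so suspension gives an isomorphism of groups
\[
\Hom_{\sH_\bullet(k)}(\Sigma^n_{\P^1}U_{1+},\Sigma^n_{\P^1}U_{2+})\to
\Hom_{\sH_\bullet(k)}(\Sigma^{n+1}_{\P^1}U_{1+},\Sigma^{n+1}_{\P^1}U_{2+})
\]
for all $n\ge d+2$. The colimit of these groups is $[U_{1+},U_{2+}]$. Thus a pair of inverse stable isomorphisms comes from a pair of inverse isomorphisms at stage $n$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{IntroThm:Surface}]
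Take $\chi=\chi_{p,q}$ with $p$ large, $X=D^\chi$ and $Y=Y_\chi$. As $\chi$ is surjective, $\Lambda=\Spec L$ is a closed point of degree nine. Assertion (1) is proposition~\ref{prop:Hasse}. Applying proposition~\ref{prop:Stable} to $X$ and to $Y$ gives an isomorphism $X_+\cong Y_+$ with motive $\phi_Y^{-1}\phi_X$, so (2) follows from proposition~\ref{prop:Motive}. Lemma~\ref{lem:Desuspend} gives (3).
\end{proof}

For a finite \'etale morphism $S'\to S$, Bachmann and Hoyois \cite[\S\S3, 4]{BH} construct a norm functor $\SH(S')\to\SH(S)$, which sends $U_+$ to $(R_{S'/S}U)_+$ for $U$ smooth and quasi-projective over $S'$. In particular, for two such schemes,
\begin{equation}\label{eqn:Norm}
U_+\cong U'_+\text{ in }\SH(S')\ \Longrightarrow\ (R_{S'/S}U)_+\cong(R_{S'/S}U')_+\text{ in }\SH(S).
\end{equation}
From here on, $k$ is an arbitrary number field.

\begin{proof}[Proof of theorem~\ref{IntroThm:All}]
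Let $k'=k(\mu_{105})$, let $X'$ and $Y'$ be the surfaces over $k'$ given by theorem~\ref{IntroThm:Surface}, and set $X=R_{k'/k}X'$, $Y=R_{k'/k}Y'$. Then
\[
X(k)=X'(k')=\0,\qquad X(k_v)=\prod_{w|v}X'(k'_w)\neq\0.
\]
The variety $Y$ is birational to the affine space $R_{k'/k}\A^2$, and $X_+\cong Y_+$ by \eqref{eqn:Norm}.
\end{proof}

\section{Motives and blow-ups}\label{sec:Blowup}
In the next section we will have control over the motive of a dense open subset of our variety. Here we show how to pass from this to a statement about a projective model. The idea of working modulo $\LL$ is borrowed from Larsen and Lunts \cite{LL}.

Let $\mathcal V\subset K_0(\DM^\eff_\gm(k))$ be the subgroup generated by the motives of smooth projective $k$-schemes. It is stable under multiplication by $[\LL]$. By resolution of singularities, the Gysin triangle and induction on dimension, it contains $[M(Z)]$ for every smooth $Z$. For a smooth variety $U$, let $\tilde M(U)$ be the fiber of $M(U)\to\Z$.

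\begin{Def}
A smooth variety $U$ is {\em motivically rational} if $\tilde M(U)\cong N\otimes\LL$ for some $N\in\DM^\eff_\gm(k)$ with $[N]\in\mathcal V$.
\end{Def}

\begin{lem}\label{lem:Invariance}
Let $U$ and $U'$ be smooth varieties which are birational, or which have isomorphic motives. If $U$ is motivically rational, then so is $U'$. Each smooth $k$-rational variety is motivically rational.
\end{lem}

\begin{proof}
The group $\Hom(M(U),\Z)=\Z$ is generated by the structure map, so $M(U)$ determines $\tilde M(U)$.

For the birational case it suffices to consider a dense open immersion $U_1\subset U_2$. Stratify the complement by smooth schemes. The Gysin triangles show that the cone of $\tilde M(U_1)\to\tilde M(U_2)$ is an iterated extension of motives $M(Z)\otimes\LL^c$, with $Z$ smooth and $c\ge1$. By the cancellation theorem, $-\otimes\LL$ is fully faithful on $\DM^\eff_\gm(k)$. The objects $N\otimes\LL$ with $N$ effective and $[N]\in\mathcal V$ therefore form a triangulated subcategory. It contains our cone, so it contains $\tilde M(U_1)$ if and only if it contains $\tilde M(U_2)$.

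The last assertion follows, since $\tilde M(\A^n)=0$.
\end{proof}

\begin{lem}\label{lem:Relation}
Let $W$ be a smooth projective motivically rational variety with a 0-cycle of degree one. There are connected smooth projective $k$-schemes $Z_i$, indexed by a finite set $I\amalg I'$, and an isomorphism
\begin{equation}\label{eqn:Relation}
M(W)\oplus\bigoplus_{i\in I}M(Z_i)\otimes\LL\ \cong\ \Z\oplus\bigoplus_{i\in I'}M(Z_i)\otimes\LL.
\end{equation}
\end{lem}

\begin{proof}
We use Bondarko's bounded weight structure on $\DM^\eff_\gm(k)$. Its heart is the category of effective Chow motives, and the inclusion of the heart induces an isomorphism on $K_0$ \cite[theorem 5.3.1, \S6.5]{Bondarko}.

The 0-cycle splits $M(W)$ as $\Z\oplus(N\otimes\LL)$, with $N\in\DM^\eff_\gm(k)$ and $[N]\in\mathcal V$. Thus $N$ is a Chow motive, and
\[
\Hom(N,C[j])=\Hom(C,N[j])=0
\]
for all effective Chow motives $C$ and all $j>0$. This places $N$ in the heart. Since $[N]\in\mathcal V$, there are smooth projective schemes $A$, $A'$ and an effective Chow motive $C$ with
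\[
N\oplus M(A)\oplus C\cong M(A')\oplus C.
\]
Adding a complementary summand, we may assume that $C$ is the motive of a smooth projective scheme. Now tensor with $\LL$ and add $\Z$.
\end{proof}

We next describe the motives that one can add by blowing up. Fix $c\ge2$, and let $\mathcal P_c$ be the group of $p\in\Z[x]$ with $p(0)=0$ and $p(x)=x^cp(1/x)$. For $1\le u\le c/2$, set
\[
e_u=(1+\ldots+x^{u-1})(x+\ldots+x^{c-u})=\sum_{j=1}^u(x^j+\ldots+x^{c-j}).
\]
The second expression shows that the $e_u$ form a basis of $\mathcal P_c$. Hence so do the polynomials
\[
b_1=e_1,\qquad b_u=e_1+e_u\quad(2\le u\le c/2).
\]
Let $\mathcal P_c^+$ be the monoid generated by the $b_u$.

\begin{lem}\label{lem:Moves}
Let $Z\subset S$ be smooth projective $k$-schemes, with $Z$ of pure codimension $c\ge\max(2,2\dim Z)$. For each $u$ with $1\le u\le c/2$, there is a sequence of blow-ups $S'\to S$, with smooth centers lying over $Z$, such that
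\[
M(S')\cong M(S)\oplus M(Z)\cdot b_u.
\]
\end{lem}

\begin{proof}
Blowing up $Z$ adds $M(Z)\cdot e_1$. Suppose $u\ge2$. As $c-u\ge\dim Z$, a general choice of $u$ sections of a globally generated twist of the normal bundle spans a subbundle of rank $u$. This gives a $\P^{u-1}$-bundle over $Z$ inside the exceptional divisor, of codimension $c-u+1$ in the blow-up. Blowing up this subscheme adds $M(Z)\cdot e_u$.
\end{proof}

A variety without rational points need not contain a copy of a given $Z$. The auxiliary varieties $X$ and $Y$ in the next statement are there to overcome this difficulty.

\begin{prop}\label{prop:Blowup}
Let $W$ be a smooth projective motivically rational variety. Let $X$ and $Y$ be smooth projective varieties of dimension $d$, with $Y$ $k$-rational and $M(X)\cong M(Y)$, and suppose there is a morphism $X\to W$. Then, for some $m$, there is a sequence of blow-ups with smooth centers
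\[
W'\to W\times Y\times\P^m
\]
such that $M(W')$ is isomorphic to the motive of a smooth projective $k$-rational variety.
\end{prop}

\begin{proof}
As $Y$ has a $k$-point, $X$ has a 0-cycle of degree one, and hence so does $W$. We thus have an isomorphism \eqref{eqn:Relation}. Let $n=\dim W$, which we may assume positive, and let $z_i=\dim Z_i$. Dualizing \eqref{eqn:Relation} and tensoring with $\LL^n$ gives
\begin{equation}\label{eqn:Dual}
M(W)\oplus\bigoplus_{i\in I}M(Z_i)\otimes\LL^{n-1-z_i}\ \cong\ \LL^n\oplus\bigoplus_{i\in I'}M(Z_i)\otimes\LL^{n-1-z_i}.
\end{equation}
Take $s$ large compared to $d$ and the $z_i$, and set $m=2s-1$, $l=n+m$ and $c_i=l-z_i$. Multiply \eqref{eqn:Relation} by $1+\ldots+x^{s-1}$, multiply \eqref{eqn:Dual} by $x^s+\ldots+x^m$, and take the direct sum. The terms $M(W)$ add up to $M(W\times\P^m)$, and $M(Z_i)$ occurs with the coefficient
\[
p_i=\sum_{j=1}^s(x^j+x^{c_i-j})\in\mathcal P_{c_i}.
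\]
The remaining terms on the right are given by $\sum_{j=0}^{s-1}(x^j+x^{l-j})$. We complete them to $M(\P^l)$ by adding $\Z\cdot p_0$ to both sides, where $p_0=x^s+\ldots+x^{l-s}\in\mathcal P_l$. Adjoining an index $0$ to $I$, with $Z_0=\Spec k$ and $c_0=l$, we obtain
\[
M(W\times\P^m)\oplus\bigoplus_{i\in I}M(Z_i)\cdot p_i\ \cong\ M(\P^l)\oplus\bigoplus_{i\in I'}M(Z_i)\cdot p_i.
\]
For each $i$, choose $p_i^-\in\mathcal P^+_{c_i}$ with $p_i+p_i^-\in\mathcal P_{c_i}^+$, and add $M(Z_i)\cdot p_i^-$ to both sides. The result is an isomorphism
\begin{equation}\label{eqn:Balanced}
M(W\times\P^m)\oplus\bigoplus_iM(Z_i)\cdot q_i\ \cong\ M(\P^l)\oplus\bigoplus_iM(Z_i)\cdot q'_i,
\end{equation}
with $q_i,q_i'\in\mathcal P^+_{c_i}$, where $i$ now runs over $I\amalg I'$.

Since $s$ is large, the $Z_i$ embed in $\P^l$, and general translates give any finite number of pairwise disjoint copies of them. By lemma~\ref{lem:Moves}, the right-hand side of \eqref{eqn:Balanced} is the motive of an iterated blow-up $Y_1$ of $\P^l$.

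Similarly, $\P^m$ contains any finite number of pairwise disjoint copies of the $Z_i\times X$. Using the given map $X\to W$ and a constant map to $Y$, we lift these to disjoint closed subschemes of $W\times Y\times\P^m$. A copy of $Z_i\times X$ has codimension $c_i$. By lemma~\ref{lem:Moves} there is an iterated blow-up $W'$ with
\[
M(W')\cong M(W\times Y\times\P^m)\oplus\bigoplus_iM(Z_i\times X)\cdot q_i.
\]
As $M(X)\cong M(Y)$, this is the tensor product of $M(Y)$ with the left-hand side of \eqref{eqn:Balanced}. Thus $M(W')\cong M(Y\times Y_1)$.
\end{proof}

\section{The \'etale Brauer--Manin set}\label{sec:Etale}
Let $W$ be a smooth projective variety over $k$. Recall that an adelic point lies in $W(\mathbf A_k)^{\et,\Br}$ if, for each torsor $W_1\to W$ under a finite $k$-group scheme, it lifts to an adelic point of some twist of $W_1$ which is orthogonal to the Brauer group of that twist. A smooth projective variety $Z$ over a field $K$ is {\em universally $\CH_0$-trivial} if the degree map $\CH_0(Z_{K'})\to\Z$ is an isomorphism for all fields $K'\supset K$. This property is a stable birational invariant, and it depends only on $M(Z)$.

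The following lemma is a version of Poonen's argument \cite{Poonen}.

\begin{lem}\label{lem:Poonen}
Let $\nu:W\to B$ be a morphism of smooth projective varieties over $k$. Suppose that
\begin{enumerate}
\item $\nu$ induces an isomorphism of geometric \'etale fundamental groups,
\item the generic fiber of $\nu$ is a universally $\CH_0$-trivial variety,
\item for some $b\in B(k)$, the fiber $W_b$ has an adelic point $(w_v)$.
\end{enumerate}
Then $(w_v)\in W(\mathbf A_k)^{\et,\Br}$.
\end{lem}

\begin{proof}
By (1), $\nu$ is also an isomorphism on arithmetic fundamental groups, so each torsor over $W$ under a finite $k$-group scheme is pulled back from $B$. Twist the torsor over $B$ so that $b$ lifts to a $k$-point $b_1$. Let $B_1$ be the connected component containing $b_1$, and let $W_1=W\times_BB_1$. Then $(w_v,b_1)$ is an adelic point of $W_1$. By global reciprocity it is orthogonal to the image of $\Br B_1$. It thus suffices to show that $\Br B_1\to\Br W_1$ is surjective.

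Let $K=k(B_1)$ and take $\alpha\in\Br W_1$. By (2), the restriction of $\alpha$ to the generic fiber comes from a class $\alpha_0\in\Br K$ \cite[theorem 1.4]{ACP}. The generic fiber also has a 0-cycle $\sum r_jx_j$ of degree one, and
\[
\alpha_0=\sum_jr_j\operatorname{cores}_{K(x_j)/K}\alpha(x_j).
\]
As $W_1\to B_1$ is proper, $\alpha(x_j)$ is unramified at every valuation of $K(x_j)$ lying over a prime divisor of $B_1$. Residues commute with corestriction, so $\alpha_0$ is unramified on $B_1$. By purity $\alpha_0\in\Br B_1$. Its pull-back to $W_1$ agrees with $\alpha$ at the generic point, hence equals $\alpha$.
\end{proof}

We turn to the construction. Let $X$ and $Y$ be as in theorem~\ref{IntroThm:All}. Let $k'=k(\mu_{105})$, let $D$ be the surface of lemma~\ref{lem:Split} over $k'$, and consider the Weil restriction of its genus one fibration,
\[
\Pi:B=R_{k'/k}D\to R_{k'/k}\P^1.
\]
We know that $B(k)=D(k')$ is non-empty, and that $\Pi(B(k))$ is finite by proposition~\ref{prop:Finite}. By proposition~\ref{prop:Stable} with $\chi=1$, and \eqref{eqn:Norm}, $B$ has the motive of a smooth projective $k$-rational variety.

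Choose an affine open subset $O\subset R_{k'/k}\P^1$ containing $\Pi(B(k))$, and a closed point $o\in O\setminus\Pi(B(k))$ over which $\Pi$ is smooth. By the Chinese remainder theorem, there is a regular function on $O$ which takes the value $1$ on $\Pi(B(k))$ and lies in $\mathfrak m_o\setminus\mathfrak m_o^2$. Let $g$ be its pull-back to $\Pi^{-1}(O)$, and let $U\subset\Pi^{-1}(O)$ be the locus where $g\neq0$. Then
\begin{itemize}
\item[(a)] $B(k)\subset U$, and $g=1$ on $B(k)$,
\item[(b)] $g$ vanishes to order one along some prime divisor of $\bar B$.
\end{itemize}
Let $U'\to U$ be the \'etale double cover obtained by adjoining $\sqrt g$, and set
\[
W_U=R_{U'/U}(X\times U')=(U'\times X\times X)/(\Z/2).
\]
Here $\Z/2$ acts on $U'$ by the covering involution, and exchanges the two copies of $X$. The map $W_U\to U$ is smooth and projective. Choose a smooth projective compactification $W_0$ of $W_U$ to which it extends as a morphism $\nu:W_0\to B$. By properness, $\nu^{-1}(U)=W_U$.

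\begin{lem}\label{lem:W0Motive}
$W_0$ is motivically rational, and the generic fiber of $\nu$ is universally $\CH_0$-trivial.
\end{lem}

\begin{proof}
Let $Y_U=R_{U'/U}(Y\times U')$. Pull back the isomorphism $X_+\cong Y_+$ to $U'$ and apply \eqref{eqn:Norm}. This gives $W_{U+}\cong Y_{U+}$ in $\SH(U)$. Restricting to the generic point of $U$, we see that the two generic fibers have isomorphic motives. The generic fiber of $Y_U$ is $k(B)$-rational, which proves the second assertion.

Applying instead the left adjoint of pull-back along $U\to\Spec k$ gives $M(W_U)\cong M(Y_U)$. Now $W_0$ is birational to $W_U$, the variety $Y_U$ is birational to $B\times\A^{2\dim Y}$, and the latter has the motive of a $k$-rational variety. The first assertion follows from lemma~\ref{lem:Invariance}.
\end{proof}

The next proof adapts the classical computation of the fundamental group of a symmetric square.

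\begin{lem}\label{lem:Pi1}
$\nu$ induces an isomorphism of geometric fundamental groups.
\end{lem}

\begin{proof}
We embed $\bar k$ in $\C$, and use complex points and topological fundamental groups. Fix $x\in X(\C)$ and let $H=\pi_1(X,x)$. As $X$ has the integral motive of a rational variety, $H_1(X,\Z)=0$, so $H$ is perfect.

The fiber bundle $W_U\to U$ has fiber $X\times X$, and the point $(x,x)$ defines a section $\sigma$. Since $\pi_1(W_U)\to\pi_1(W_0)$ is surjective, $\pi_1(W_0)$ is generated by the images of $H\times H$ and of $\sigma_*\pi_1(U)$. The map $\sigma:U\to W_0$ extends over the complement of a subset of codimension at least two in $B$. It therefore induces a homomorphism $\sigma_*:\pi_1(B)\to\pi_1(W_0)$, with $\nu_*\sigma_*=\id$.

Let $\mu\in\pi_1(U)$ be a meridian of the divisor in (b). The monodromy of $\mu$ exchanges the two factors of $X\times X$, so conjugation by $\sigma_*\mu$ sends $(\gamma,1)\in H\times H$ to $(1,\gamma)$. But $\mu$ dies in $\pi_1(B)$, so $(\gamma,1)$ and $(1,\gamma)$ have the same image in $\pi_1(W_0)$. The two commuting copies of $H$ thus have the same image. This image is an abelian quotient of $H$, and hence is trivial. Therefore $\sigma_*$ is surjective, and $\nu_*$ is its inverse.
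\end{proof}

\begin{proof}[Proof of theorem~\ref{IntroThm:Etale}]
By (a), the fiber of $\nu$ over each $b\in B(k)$ is isomorphic to $X\times X$. Thus $W_0(k)=\0$, while each such fiber has adelic points. As $B(k)\neq\0$, the diagonal of one of these fibers gives a morphism $X\to W_0$.

By lemma~\ref{lem:W0Motive} and proposition~\ref{prop:Blowup}, there is a sequence of blow-ups with smooth centers
\[
W\to W_0\times Y\times\P^m
\]
such that $W$ has the motive of a smooth projective $k$-rational variety. This is (1). Since $W$ maps to $W_0$, we have (3).

For (2), we apply lemma~\ref{lem:Poonen} to $W\to B$. Products with rational varieties and blow-ups do not change the fundamental group, so the first hypothesis holds by lemma~\ref{lem:Pi1}. The generic fiber is smooth, projective and stably birational to that of $\nu$, so the second holds by lemma~\ref{lem:W0Motive}. Finally, $Y(k)\neq\0$, and a blow-up with smooth center is surjective on points with values in any field. Thus the fiber of $W$ over a point of $B(k)$ has adelic points, which is the third hypothesis.
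\end{proof}

\section{Remaining questions}
All of our examples depend on Faltings' theorem, through proposition~\ref{prop:Finite}. For this reason we cannot name a prime $p$ for which proposition~\ref{prop:Hasse} applies, although all but finitely many primes $p\equiv-1\pmod9$ will do. For the same reason, the examples are not simply connected.

For rationally connected varieties one expects the opposite answer to question (2) of the introduction. If such a variety has the motive of a $k$-rational variety, then its Brauer group is $\Br k$. Colliot-Th\'el\`ene's conjecture, that the Brauer--Manin obstruction is the only one for rationally connected varieties, would then give the Hasse principle. We leave open the following questions.
\begin{enumerate}
\item[(4)] Does theorem~\ref{IntroThm:Surface}(3) hold for $n=1,2,3$? By \cite{AH1}, simplicial suspensions alone never suffice.
\item[(5)] Can one replace the Chow motive with the $\P^1$-stable homotopy type in theorem~\ref{IntroThm:Etale}?
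\item[(6)] Is there a geometrically simply connected variety $X$ as in theorem~\ref{IntroThm:All}?
\end{enumerate}

\end{document}
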